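# Absolute continuity of the density of states for some random trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the limiting eigenvalue distribution of the Erdős–Rényi graph $G(n,c/n)$ has no singular continuous part, and that its absolutely continuous part has an almost everywhere positive density for every $c>1$. We also prove that the density of states of the Anderson model on the Bethe lattice is absolutely continuous for every single-site law, including Bernoulli laws at any disorder. Both results follow from a theorem on Galton–Watson trees. The central step adapts the one-step Euler argument of Fournier and Printems to the recursion satisfied by the Green function.

## 1. Introduction

This paper concerns the density of states of random trees whose randomness may be entirely discrete. There is then no continuous parameter to average over, and Wegner's argument [19] does not apply. We show that branching alone makes this measure absolutely continuous outside an explicit countable set.

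The method comes from Fournier and Printems [12]. They compare the solution $X$ of a stochastic differential equation with a variable $Z$ obtained by freezing the coefficient during a last short time step. The characteristic function of $Z$ is computed by conditioning, and replacing $X$ by $Z$ costs at most $|\xi|\,\mathbb E|X-Z|$ at frequency $\xi$. The step is then chosen as a function of $\xi$.

On a tree, the Green function at the root is a rational function of the Green functions of many independent branches. We freeze its partial derivatives by conditioning on the leading binary digits of these variables. The remaining digits play the part of the Brownian increment. This shows that a Fourier transform tends to zero, and a second use of branching makes it square integrable.

The independence of the branches is essential, and we obtain nothing on $\mathbb Z^d$. Our constants are not effective. The results concern averaged spectral measures, so they do not decide between localization and delocalization.

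We now describe the two applications and what was known about them.

### Erdős–Rényi graphs

The empirical eigenvalue distribution of the adjacency matrix of $G(n,c/n)$ converges to a deterministic measure $\mu_c$; see Khorunzhy, Shcherbina and Vengerovsky [13] and Bordenave, Lelarge and Salez [6]. Its atoms are the totally real algebraic integers; see Salez [17]. Bordenave, Sen and Virág [7] proved that $\mu_c$ has a continuous part if and only if $c>1$, leaving the nature of that part open. Coste and Salez [11] found a transition at $c=e$ in the behaviour of $\mu_c$ near zero. Arras and Bordenave [5] obtained an absolutely continuous part for sufficiently large $c$, by proving that the limiting tree itself has absolutely continuous spectrum.

We determine the type of $\mu_c$ for all $c$. There is never a singular continuous part, and for every $c>1$ the absolutely continuous part is equivalent to Lebesgue measure (Theorem 6.1). To our knowledge, a singular continuous part had not been excluded for any $c>1$, and an absolutely continuous part was known only for large $c$.

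### The Anderson model on the Bethe lattice

The density of states is absolutely continuous when the single-site law has a bounded density [19]. Acosta and Klein [2] proved analyticity for laws close to a Cauchy law. For singular laws, the theorem of Klein [14] gives absolute continuity at weak disorder, inside the unperturbed band.

We prove absolute continuity on the whole line, with no assumption on the single-site law (Theorem 7.1). The corresponding statement on $\mathbb Z$ is false for Bernoulli potentials at large disorder; see Carmona, Klein and Martinelli [10].

### Tools from earlier work

The use of characteristic functions in the tree recursion goes back to Abou-Chacra, Anderson and Thouless [1], and its relation with Cauchy laws appears in Miller and Derrida [16]. The Hilbert norms of Section 5 are related to those of Campanino and Klein [9], where Fourier decay is assumed for the potential. Section 3 adapts the mass transport by which Salez [18] computes spectral atoms, together with the flux identity used by Aizenman, Sims and Warzel [3]. Li [15] proved Fourier decay for stationary measures of random Möbius maps under a moment assumption. We need a statement that is uniform in the spectral parameter and assumes no moment.

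Two classical lemmas will be used throughout. We write $\mathbb H$ for the open upper half-plane.

**Lemma 1.1.** *Let $\mu$ be a finite positive measure on $\mathbb R$ and $g(z)=\int(x-z)^{-1}\mu(dx)$. If $g$ is bounded on the intersection of $\mathbb H$ with a disc centred at $\lambda\in\mathbb R$, then $\mu$ has a bounded density near $\lambda$.*

*Proof.* The measures $\pi^{-1}\operatorname{Im}g(x+i\eta)\,dx$ converge weakly to $\mu$ as $\eta\downarrow0$, and their densities are uniformly bounded near $\lambda$. ∎

For $\zeta\in\mathbb H$, let $\mathrm{Cau}(\zeta)$ be the Cauchy law with centre $\operatorname{Re}\zeta$ and width $\operatorname{Im}\zeta$. Its characteristic function is $e^{i\xi\zeta}$ for $\xi\ge0$.

**Lemma 1.2.** *If $X$ and $X'$ are independent with laws $\mathrm{Cau}(\zeta)$ and $\mathrm{Cau}(\zeta')$, then $X+X'$ has law $\mathrm{Cau}(\zeta+\zeta')$ and $-1/X$ has law $\mathrm{Cau}(-1/\zeta)$.*

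*Proof.* For the first claim, multiply the characteristic functions. For the second, apply Poisson's formula to $\zeta\mapsto e^{-i\xi/\zeta}$, which is bounded and holomorphic on $\mathbb H$ when $\xi\ge0$. ∎

Section 2 states the general theorem. Its proof occupies Section 3 (tightness), Section 4 (the freezing argument) and Section 5 (square integrability). Sections 6 and 7 treat the two applications.

## 2. Galton–Watson trees

Let $p=(p_k)_{k\ge0}$ be an offspring law with mean in $(1,\infty)$, and let $T$ be a Galton–Watson tree with this law and root $o$. We allow the root to have a different offspring law, and call the tree *standard* when it does not. The vertices carry i.i.d. copies $V_v$ of a real random variable $V$, independent of $T$. We assume that either $V$ or the degrees are bounded. The operator
$$
(H\psi)(v)=\sum_{w\sim v}\psi(w)+V_v\psi(v)
$$
is then a.s. essentially self-adjoint on finitely supported functions. Indeed, one of its two terms is bounded, and the adjacency operator is essentially self-adjoint by [6].

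Let $\mu_T$ be the spectral measure of $H$ at the root. The *density of states* is $\bar\mu=\mathbb E\mu_T$.

Let $\mathcal A$ be the set of $\lambda\in\mathbb R$ such that, for some finite tree carrying i.i.d. copies of $V$, the number $\lambda$ is an eigenvalue with positive probability. This set is countable.

**Theorem 2.1.** *Assume that $p$ and the law of $V$ are not both Dirac masses, and that one of the following holds:*

*(H1) $V$ takes countably many values;*

*(H2) a.s., every vertex has at least two children.*

*Then the restriction of $\bar\mu$ to $\mathbb R\setminus\mathcal A$ is absolutely continuous. If (H2) holds and both $V$ and the degrees are bounded, then $\bar\mu$ has a bounded density near every $\lambda\notin\mathcal A$.*

The case $V=0$ includes supercritical percolation on regular trees, and the local limits of supercritical configuration models whose degree law is non-constant and has a second moment. Under (H1), the finite trees only charge $\mathcal A$.

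Let $T_v$ be the weighted subtree formed by $v$ and its descendants. We call $v$ *alive* if $T_v$ is infinite. For $z\in\mathbb H$, put $\Gamma_v=\langle\delta_v,(H_{T_v}-z)^{-1}\delta_v\rangle\in\mathbb H$. The Schur complement formula gives
$$
\Gamma_v=-\frac1{\Sigma_v},\qquad \Sigma_v=z-V_v+\sum_{w\text{ child of }v}\Gamma_w. \tag{2.1}
$$

In Sections 3–5 we make the assumptions of Theorem 2.1, fix $\lambda\notin\mathcal A$, and fix a sequence $z_j\in\mathbb H$ tending to $\lambda$. Green functions are evaluated at $z=z_j$, and the index $j$ is often omitted.

## 3. Tightness

We first show that the Green function does not escape to infinity.

**Proposition 3.1.** *For the standard tree, the sequence $(\Gamma_o(z_j))_j$ is tight in $\mathbb C$.*

*Proof.* We work on the tree whose root has $k+1$ children with probability proportional to $p_k/(k+1)$. This weighted tree is unimodular, that is, it satisfies the mass transport principle.

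We use the following facts from Aldous and Lyons [4]. Unimodularity is preserved by adding equivariant marks and by taking weak limits. If $S$ is an equivariant set of vertices whose connected components are all infinite, then [4, Theorem 6.1]
$$
\mathbb E[\mathbf 1_{o\in S}\deg_S(o)]\ge2\,\mathbb P(o\in S), \tag{3.1}
$$
where $\deg_S(o)$ is the number of neighbours of $o$ in $S$.

*Step 1.* Let $G_v$ be the diagonal Green function of the whole tree. For $v\sim w$, let $\Gamma_{vw}$ be the Green function at $w$ of the component containing $w$ when the edge $vw$ is deleted. Then
$$
-\frac1{G_v}=z-V_v+\sum_{u\sim v}\Gamma_{vu}=\Gamma_{vw}-\frac1{\Gamma_{wv}}, \tag{3.2}
$$
and consequently
$$
G_w=\Gamma_{vw}(1+\Gamma_{vw}G_v),\qquad
\frac1{G_vG_w}=\frac{(\Gamma_{vw}\Gamma_{wv}-1)^2}{\Gamma_{vw}\Gamma_{wv}}. \tag{3.3}
$$
Set $\theta_{vw}=\operatorname{Im}\Gamma_{vw}/\operatorname{Im}(-1/G_v)\in[0,1]$. Taking imaginary parts in (3.2) gives
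$$
\sum_{w\sim v}\theta_{vw}\le1,\qquad
\theta_{vw}\theta_{wv}=|\Gamma_{vw}\Gamma_{wv}|^2(1-\theta_{vw})(1-\theta_{wv}). \tag{3.4}
$$
If $G_v$ and $G_w$ both tend to infinity, then $\Gamma_{vw}\Gamma_{wv}\to1$ by (3.3), so that
$$
\theta_{vw}+\theta_{wv}\to1. \tag{3.5}
$$
Finally, for a fixed $v$ and $w\sim v$,
$$
\theta_{wv}=\frac{\kappa_w}{\kappa_w+\kappa_w'},\qquad
\kappa_w=\frac{|\Gamma_{vw}|^2}{\operatorname{Im}\Gamma_{vw}},\qquad
\kappa_w'=\frac{|z-V_v+\sum_{u\ne w}\Gamma_{vu}|^2}{\operatorname{Im}z+\sum_{u\ne w}\operatorname{Im}\Gamma_{vu}}, \tag{3.6}
$$
where $u$ runs over the neighbours of $v$.

*Step 2.* Suppose that the proposition fails. Along a subsequence there are $t>0$, $L_j\to\infty$ and a closed quadrant $Q$ such that, for the standard tree,
$$
\mathbb P(\Gamma_o\in Q,\ |\Gamma_o|\ge L_j)\ge t.
$$
On the unimodular tree, view $G_v$ and $\Gamma_{vw}$ as marks in the Riemann sphere, and $\theta_{vw}$ as a mark in $[0,1]$. Along a further subsequence, the marked trees converge in law to a unimodular marked tree. By Skorokhod's theorem we may assume a.s. convergence. Let $S=\{v:G_v\to\infty\}$.

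If $v\in S$ has a neighbour $w\notin S$, then $\Gamma_{vw}\to0$ by (3.3). Suppose that $S$ has a finite component $U$. The restriction of the resolvent to $U$ is the inverse of
$$
H_U-z_j-\operatorname{diag}\Big(\sum_{w\sim v,\ w\notin U}\Gamma_{vw}\Big)_{v\in U}.
$$
This matrix tends to $H_U-\lambda$ and its inverse is unbounded, so $\lambda$ is an eigenvalue of $H_U$. Since $\lambda\notin\mathcal A$, a.s. no finite subtree has this property. Thus (3.1) applies to $S$.

In the limiting tree, (3.4), (3.5) and mass transport give
$$
\mathbb P(o\in S)\ge\mathbb E\Big[\mathbf 1_{o\in S}\sum_{w\sim o}\theta_{ow}\Big]
=\frac12\mathbb E[\mathbf 1_{o\in S}\deg_S(o)]+\mathbb E\Big[\mathbf 1_{o\notin S}\sum_{w\sim o,\,w\in S}\theta_{wo}\Big]. \tag{3.7}
$$
By (3.1), the last expectation is zero.

*Step 3.* Choose a possible degree $k\ge2$ for the root. Let $\mathcal E_j$ be the event that $o$ has degree $k$ and that all the $\Gamma_{ow}$ lie in $Q$ and have modulus at least $L_j$. Its probability is at least $t^k\,\mathbb P(\deg o=k)$. Hence, with positive probability, infinitely many $\mathcal E_j$ occur.

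Along these indices, every non-empty sum of the $\Gamma_{ow}$ tends to infinity, because its terms lie in one quadrant. By (3.2), $G_o\to0$, $\Gamma_{wo}\to0$ and $G_w\to\infty$ for all $w\sim o$. Thus $o\notin S$, while all its neighbours are in $S$.

In (3.6) with $v=o$, the Cauchy–Schwarz inequality gives, for large such $j$,
$$
\kappa'_w\le\frac{2|\sum_{u\ne w}\Gamma_{ou}|^2}{\sum_{u\ne w}\operatorname{Im}\Gamma_{ou}}\le2\sum_{u\ne w}\kappa_u.
$$
Therefore $\sum_{w\sim o}\theta_{wo}\ge1/2$. The last expectation in (3.7) is then positive, a contradiction. ∎

## 4. Fourier decay

In this section, $\mathbb P$ is the law of the standard weighted tree conditioned to be infinite. The following proposition is the main step.

**Proposition 4.1.** *There is a subsequence of $(z_j)$ along which, for every event $B$ determined by the weighted tree,*
$$
\mathbb E\big[\mathbf 1_Be^{i\xi\Gamma_o(z_j)}\big]\longrightarrow0\qquad\text{as }\min(\xi,j)\to\infty.
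$$

*Proof.* Let $X$ have conditional law $\mathrm{Cau}(\Gamma_o)$ given the weighted tree. The expectation in the statement equals $\mathbb E[\mathbf 1_Be^{i\xi X}]$. Let $\nu_j$ be the law of $X$. By Proposition 3.1, we may pass to a subsequence along which $\nu_j$ converges weakly to a probability measure $\nu$ on $\mathbb R$. No further extraction will be needed.

The norm $\|g\|$ of a real Möbius map is the Euclidean norm of its matrix in $SL_2(\mathbb R)$.

*Step 1: one branch.* Single out the first alive child of the root. By (2.1) and Lemma 1.2, $\nu_j$ is stationary for the random map
$$
x\mapsto-\frac1{R+x}. \tag{4.1}
$$
Here $R$ is the sum of $-V_o$, a variable with law $\mathrm{Cau}(z_j)$, and independent variables attached to the other children. An alive child contributes a variable with law $\nu_j$. The contribution of a child $w$ which is not alive converges in law to $\Gamma_w(\lambda)$, which is finite because $\lambda\notin\mathcal A$.

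Thus $R$ converges in law to a real variable, and $\nu$ is stationary for the limiting map (4.1) on $\mathbb R\cup\{\infty\}$. In particular $\nu(\{0\})=\nu(\{\infty\})=0$.

The limiting $R$ is not constant. This is clear if $V$ is not constant. Suppose that both are constant, so that $p$ is not a Dirac mass. Since the root can have two alive children, $\nu=\delta_a$ for some $a\ne0$.

- If $p_0=0$, then $R=\lambda-V+(N-1)a$, where the number $N$ of children is not constant. This is a contradiction.
- If $p_0>0$, choose $k\ge2$ with $p_k>0$. A root with $k$ children can have either $k$ or $k-1$ of them alive. Hence every finite tree of positive probability has Green function $a$ at $\lambda$. But a single vertex and a star with $k$ leaves give different values.

The group generated by the limiting maps therefore contains a non-trivial translation. It is non-compact and, as (4.1) moves $\infty$, it has no finite orbit. For such a random walk, Furstenberg's theory [8, Chapters II and III] gives two facts without any moment assumption. The stationary measure $\nu$ has no atom. Moreover, if $g=g_1\circ\dots\circ g_n$ is a product of independent steps, then the image measure $g\nu$ converges a.s., as $n\to\infty$, to a Dirac mass whose position has law $\nu$.

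Fixing $n$ large and then letting $j\to\infty$, we obtain the following. For all $\varepsilon,r>0$ there is $\Lambda$ such that, for large $j$, there is a random Möbius map $g$ with $\mathbb E[g\nu_j]=\nu_j$ and
$$
\mathbb P\big(\|g\|\le\Lambda,\ |X'|\le\Lambda,\ |g(X')-g(X'')|\le r\big)\ge1-2\varepsilon. \tag{4.2}
$$
Here $g,X',X''$ are independent, and $X',X''$ have law $\nu_j$.

*Step 2: many branches.* Fix $M\ge1$, and let $\Omega_n$ be the event that generation $n$ contains at least $M$ alive vertices. Then $\mathbb P(\Omega_n)\to1$.

Given the weighted tree, draw independent variables $X_v$ with law $\mathrm{Cau}(\Gamma_v)$ in generation $n$, and $\zeta_v$ with law $\mathrm{Cau}(z_j)$ in the earlier generations. For the earlier vertices set
$$
X_v=-\Big(\zeta_v-V_v+\sum_{w\text{ child of }v}X_w\Big)^{-1}.
$$
By Lemma 1.2, every $X_v$ has conditional law $\mathrm{Cau}(\Gamma_v)$. We may therefore take $X=X_o$.

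On $\Omega_n$, call $X_1,\dots,X_M$ the variables at the first $M$ alive vertices of generation $n$. Let $\mathcal F$ be generated by the offspring numbers, potentials and variables $\zeta_v$ before generation $n$, by the list of alive vertices in generation $n$, and by all the other $X_v$ of that generation. Given $\mathcal F$, the variables $X_1,\dots,X_M$ are i.i.d. with law $\nu_j$, and
$$
X=F(X_1,\dots,X_M)
$$
for an $\mathcal F$-measurable rational function $F$. In each variable separately, $F$ is a composition of $n$ maps of the form (4.1).

Fix $n$. By Proposition 3.1, with probability close to one uniformly in $j$, the number of vertices involved and all the $|X_v|,|V_v|,|\zeta_v|$ are bounded by a constant. All denominators in the recursion are then bounded away from zero, and remain so under a small change of the inputs. Hence, for every $\varepsilon>0$, there are $\Lambda,r_0>0$ such that the following holds on $\Omega_n$, outside an event of probability $\varepsilon$:

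> **(4.3)** We have $\max_i|X_i|\le\Lambda$. On the cube $\prod_i[X_i-r_0,X_i+r_0]$, the second derivatives of $F$ are bounded by $\Lambda$. Fixing all coordinates but one at a point of this cube gives a Möbius map of norm at most $\Lambda$.

*Step 3: randomness at every scale.* A *cell of level $k$* is an interval $[l2^{-k},(l+1)2^{-k})$ with $l\in\mathbb Z$. For a cell $I$, let $\varphi_I$ be the characteristic function of $\nu_j(\,\cdot\mid I)$. We prove the following claim.

*For every $\varepsilon>0$ there is $\kappa\in(0,1)$ such that, for large $j$ and all $k\ge0$, the inequality*
$$
|\varphi_I(t)|\le1-\kappa(2^{-k}t)^2\qquad\text{for all }|t|\le2^k \tag{4.4}
$$
*holds for all cells of level $k$, except for cells of total $\nu_j$-mass at most $\varepsilon$.*

Let $m_k(x)>0$ be the $\nu_j$-mass of the cell of level $k$ containing $x$. Suppose that $\|g\|\le\Lambda$ and $2^\ell\ge\Lambda^2(1+\Lambda^2)$. Then $|g(x)-g(x')|\ge2^{-\ell}|x-x'|$ on $[-\Lambda,\Lambda]$. The points of $[-\Lambda,\Lambda]$ sent into a given cell of level $k+\ell$ therefore lie in at most two cells of level $k$. Summing over cells, we get, for every interval $J$,
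$$
\int_{\{|x|\le\Lambda,\ g(x)\in J\}}\frac{m_{k+\ell}(g(x))}{m_k(x)}\,\nu_j(dx)\le2\,\nu_j\big(J+[-2^{-\ell},2^{-\ell}]\big). \tag{4.5}
$$

Fix $\varepsilon\in(0,1)$, and choose a quantile $q=q(j,k)$ such that
$$
\nu_j(m_k<q)\le\varepsilon\le\nu_j(m_k\le q).
$$
None of the following choices depends on $q$ or $k$.

Choose $M$ with $(1-\varepsilon)^M\le\varepsilon$, then $n$ with $\mathbb P(\Omega_n)\ge1-\varepsilon$, then $\Lambda$ as in (4.3). Put $K=2M/\varepsilon$. For each $i$, condition on $\mathcal F$ and on the inputs other than $X_i$, and apply (4.5) with $J=\mathbb R$ and a suitable $\ell=\ell_1$. By Markov's inequality,
$$
m_{k+\ell_1}(X)\le K\min_i m_k(X_i)
$$
outside an event of probability $3\varepsilon$. The minimum exceeds $q$ with probability at most $\varepsilon$. Thus
$$
\nu_j(m_{k+\ell_1}>Kq)\le4\varepsilon. \tag{4.6}
$$

Since $\nu$ has no atom, there is $r>0$ such that, for large $j$, every interval of length $4r$ has $\nu_j$-mass at most $\varepsilon^2/(2K)$. Take $g,X',X''$ and a new $\Lambda$ as in (4.2). Condition on $(g,X'')$ and apply (4.5) at level $k+\ell_1$, with $J=[g(X'')-r,g(X'')+r]$ and an admissible $\ell=\ell_2$ satisfying $2^{-\ell_2}\le r$. Its right-hand side is at most $\varepsilon^2/K$. Hence
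$$
m_{k+\ell_1+\ell_2}(g(X'))\le\frac\varepsilon K\,m_{k+\ell_1}(X')
$$
outside an event of probability $3\varepsilon$.

Put $\ell=\ell_1+\ell_2$. Since $g(X')$ has law $\nu_j$, (4.6) gives $\nu_j(m_{k+\ell}>\varepsilon q)\le7\varepsilon$. By the choice of $q$, and because $m_{k+\ell}\le m_k$,
$$
\int\frac{m_{k+\ell}}{m_k}\,d\nu_j\le9\varepsilon. \tag{4.7}
$$

For a cell $I$ of level $k$, let $\chi(I)=\sum_{I'}\nu_j(I'\mid I)^2$, the sum being over its subcells of level $k+\ell$. The integral in (4.7) equals $\sum_I\nu_j(I)\chi(I)$. The cells with $\chi(I)>1/6$ thus have total mass at most $54\varepsilon$.

If $\chi(I)\le1/6$, two independent points with law $\nu_j(\,\cdot\mid I)$ lie in equal or adjacent subcells with probability at most $3\chi(I)\le1/2$. Otherwise their distance is at least $2^{-k-\ell}$. Using $1-\cos u\ge u^2/3$ for $|u|\le1$, we find
$$
|\varphi_I(t)|^2\le1-\tfrac16\,t^24^{-k-\ell}\qquad(|t|\le2^k).
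$$
The claim follows with $\kappa=4^{-\ell}/12$, after replacing $\varepsilon$ by $\varepsilon/54$.

*Step 4: the frozen variable.* Fix $\varepsilon>0$ and take $\kappa$ from Step 3. Since $\nu_j\to\nu$ and $\nu$ has no atom, there is $A\ge2$ such that, for large $j$ and all unit vectors $(\gamma,\delta)\in\mathbb R^2$,
$$
\nu_j\big(\{x:\ 2/A\le|\gamma x+\delta|\le A/2\}\big)\ge1-\varepsilon. \tag{4.8}
$$
Set $\kappa'=\kappa/(8A^8)$, and choose $M$ with $(1-\kappa')^{M/2}\le\varepsilon$.

The event $B$ can be approximated by events depending on finitely many generations. We can thus choose $n$ and an event $B'\in\mathcal F$, both independent of $j$, with $B'\subset\Omega_n$ and $\mathbb P(B\triangle B')\le\varepsilon$. We then take $\Lambda,r_0$ as in (4.3).

For large $\xi$, define $k_0$ by $2^{k_0}\le\xi^{2/3}<2^{k_0+1}$. Let $I_i$ be the cell of level $k_0$ containing $X_i$, and let $\bar X_i$ be its left endpoint. On $\Omega_n$, put
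$$
\sigma_i=\partial_iF(\bar X),\qquad Z=F(\bar X)+\sum_{i=1}^M\sigma_i\,(X_i-\bar X_i).
$$
These quantities are a.s. well defined, because the $\zeta_v$ have densities and are independent of the other inputs. By Taylor's formula and (4.3), for large $\xi$,
$$
\mathbb E\big[\mathbf 1_{\Omega_n}|e^{i\xi X}-e^{i\xi Z}|\big]\le2\varepsilon+C\xi\,4^{-k_0}\le2\varepsilon+4C\xi^{-1/3}, \tag{4.9}
$$
where $C$ does not depend on $\xi$ or $j$. Conditional independence gives
$$
\big|\mathbb E[e^{i\xi Z}\mid\mathcal F,\bar X]\big|=\prod_{i=1}^M|\varphi_{I_i}(\xi\sigma_i)|. \tag{4.10}
$$

*Step 5: conclusion.* Fix $i$, and condition on $\mathcal F$ and $(\bar X_l)_{l\ne i}$. The variable $X_i$ still has law $\nu_j$. Since $F$ is a Möbius map in its $i$th argument,
$$
\sigma_i=\frac{s}{(\gamma\bar X_i+\delta)^2},
$$
where $s>0$ and the unit vector $(\gamma,\delta)$ are fixed by the conditioning. So is the integer $k$ defined by $2^{k-1}<A^2\xi s\le2^k$. For large $\xi$ and $j$, consider the following three properties on $\Omega_n$.

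(a) We have $k\ge k_0$. This fails with probability at most $\varepsilon$, because (4.3) implies $s\ge\Lambda^{-2}$.

(b) We have $(2A^4)^{-1}\le2^{-k}\xi\sigma_i\le1$. This fails with probability at most $\varepsilon$, by (4.8) and $|X_i-\bar X_i|\le1/A$.

(c) At least half of the mass of $I_i$ lies in cells of level $k$ satisfying (4.4). By Step 3 and Markov's inequality, the probability that (a) holds and (c) fails is at most $2\varepsilon$.

When all three hold, splitting $I_i$ into cells of level $k$ gives $|\varphi_{I_i}(\xi\sigma_i)|\le1-\kappa'$. This bound therefore fails with probability at most $4\varepsilon$ for each $i$. It fails for more than $M/2$ indices with probability at most $8\varepsilon$.

The expectation of (4.10) on $\Omega_n$ is thus at most $9\varepsilon$. Together with (4.9) and the choice of $B'$, this yields
$$
\big|\mathbb E[\mathbf 1_Be^{i\xi X}]\big|\le12\varepsilon+4C\xi^{-1/3}
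$$
for all large $\xi$ and $j$. ∎

## 5. Square integrability

We now turn this decay into an $L^2$ bound on a large event. For a random point $\zeta\in\mathbb H$ and a complex random weight $\rho$, write
$$
[\rho;\zeta]=\Big(\int_0^\infty\big|\mathbb E[\rho e^{i\xi\zeta}]\big|^2d\xi\Big)^{1/2}.
$$
We only use bounded weights such that $\zeta$ stays in a compact subset of $\mathbb H$ on $\{\rho\ne0\}$. The bracket is then finite, and it is a seminorm in $\rho$.

**Lemma 5.1.** *Let $h(\zeta)=(\alpha\zeta+\beta)/(\gamma\zeta+\delta)$, with $\alpha\delta-\beta\gamma=1$ and $\gamma\ne0$, be a composition of maps $\zeta\mapsto-1/\zeta$ and $\zeta\mapsto\zeta+Y$, where the $Y$ are deterministic and $\operatorname{Im}Y\ge0$. Put $a=\alpha/\gamma$. Then*
$$
[\rho;h(\zeta)]\le|\gamma|\,[\rho\zeta;\zeta]+|\delta|\,[\rho;\zeta],\qquad
[\rho\,(h(\zeta)-a);h(\zeta)]\le|\gamma|^{-1}[\rho;\zeta].
$$

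*Proof.* If $(\rho',\zeta')$ is an independent copy of $(\rho,\zeta)$, then
$$
[\rho;\zeta]^2=\mathbb E\Big[\frac{i\rho\overline{\rho'}}{\zeta-\overline{\zeta'}}\Big].
$$
It follows that $[\rho/\zeta;-1/\zeta]=[\rho;\zeta]$. Also $[\rho;\zeta+Y]\le[\rho;\zeta]$, because $|e^{i\xi Y}|\le1$. By composition,
$$
[\rho/(\gamma\zeta+\delta);h(\zeta)]\le[\rho;\zeta].
$$
For the first inequality, replace $\rho$ by $\rho(\gamma\zeta+\delta)$. For the second, use $h(\zeta)-a=-\gamma^{-1}(\gamma\zeta+\delta)^{-1}$. ∎

*Proof of Theorem 2.1.*

*Step 1: forks.* A *fork* is a vertex with at least two alive children. Almost surely, each alive vertex $v$ has a first fork $v^*$ in $T_v$, possibly $v$ itself. The *stem* of $v$ is the finite weighted tree $T_v\setminus T_{v^*}$, with the position of $v^*$ recorded. By (2.1),
$$
\Gamma_v=h(\Sigma_{v^*}),
$$
where $h$ depends only on the stem and on $z$, and has the form considered in Lemma 5.1. For an empty stem, $h(\zeta)=-1/\zeta$. Under (H2), all stems are empty.

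Under (H1), fix a stem of positive probability. The coefficients of $h$ are polynomials in $z$, in the potentials and in Green functions of finite trees. They remain bounded as $z\to\lambda$, since $\lambda\notin\mathcal A$. The number $a=h(\infty)$ is the Green function of the stem, or zero if the stem is empty, so it is also bounded. So is $1/\gamma=a\delta-\beta$.

Let $\mathbb P^*$ be the law of the standard weighted tree conditioned on its root being a fork. Under $\mathbb P^*$, let $M\ge2$ be the number of alive children of the root, and let $T_1,\dots,T_M$ be the subtrees rooted at their first forks. The *block* $\tau$ is the finite weighted tree left after removing $T_1,\dots,T_M$, with their positions recorded. By the branching property, the $T_i$ are i.i.d. with law $\mathbb P^*$ given $\tau$. Moreover,
$$
\Sigma:=\Sigma_o=Y+\sum_{i=1}^Mh_i(\Sigma_i), \tag{5.1}
$$
where $\Sigma_i$ is the value at the root of $T_i$. The number $Y\in\mathbb H$ and the maps $h_i$ depend only on $\tau$ and $z$. We have $\bar M:=\mathbb E^*M<\infty$.

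*Step 2: localization.* Let $0<\varepsilon\le\frac14(1+\bar M)^{-2}$. Choose a set $\mathcal K$ of blocks with $\mathbb P^*(\tau\notin\mathcal K)\le\varepsilon$. Under (H1) we take a finite set of blocks of positive probability. Under (H2) we bound $M$ and $|V_o|$ by a constant.

Let $D_0$ be the whole space, and define decreasing sequences of events by
$$
B_n=D_n\cap\{T_i\in D_n\text{ for all }i\},\qquad
D_{n+1}=\{\tau\in\mathcal K,\ T_i\in B_n\text{ for some }i\}.
$$
Put $d_n=\mathbb P^*(D_n^c)$. Then $\mathbb P^*(B_n^c)\le(1+\bar M)d_n$. Since $M\ge2$,
$$
d_{n+1}\le\varepsilon+(1+\bar M)^2d_n^2,
$$
and so $d_n\le2\varepsilon$ by induction. The intersections $B=\bigcap B_n$ and $D=\bigcap D_n$ satisfy
$$
D=\{\tau\in\mathcal K,\ T_i\in B\text{ for some }i\},\qquad
B=D\cap\{T_i\in D\text{ for all }i\}, \tag{5.2}
$$
and $\mathbb P^*(B^c)\le2(1+\bar M)\varepsilon$. These events depend neither on $\lambda$ nor on $(z_j)$.

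*Step 3: the $L^2$ bound.* Pass to the subsequence of Proposition 4.1. With brackets computed under $\mathbb P^*$, set
$$
u=[\mathbf 1_B;\Sigma]+[\mathbf 1_{D\setminus B};\Sigma],\qquad
y=[\mathbf 1_B;\Sigma]+[\mathbf 1_B\Sigma;\Sigma].
$$
For fixed $j$, the variable $\Sigma$ stays in a compact subset of $\mathbb H$ on $D$, so $u$ and $y$ are finite. We show that $y$ is bounded in $j$.

Fix $\omega>0$. Only finitely many stems occur in $\mathcal K$. For each of them, and each $A\in\{B,D\setminus B,D^c\}$, apply Proposition 4.1 to the event that the root has this stem and that the subtree at its first fork belongs to $A$. Dividing by the probability of the stem, we find $\xi_0$ such that
$$
\big|\mathbb E^*[\mathbf 1_Ae^{i\xi h(\Sigma)}]\big|\le\omega\qquad\text{for }\xi\ge\xi_0\text{ and large }j. \tag{5.3}
$$
Below, $C$ depends on $\mathcal K$ and $\lambda$, but not on $\omega$, $\xi_0$ or $j$.

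Fix $\tau\in\mathcal K$. Consider an event $P=\{T_i\in A_i\text{ for all }i\}$, where each $A_i$ is one of $B$, $D\setminus B$, $D^c$, and at least one is $B$. By (5.1),
$$
\mathbb E^*[\mathbf 1_Pe^{i\xi\Sigma}\mid\tau]=e^{i\xi Y}\prod_{l=1}^M\mathbb E^*[\mathbf 1_{A_l}e^{i\xi h_l(\Sigma)}].
$$
All factors have modulus at most one. A factor with $A_l=B$ has $L^2$ norm at most $Cy$, by Lemma 5.1. Since $M\ge2$, we can apply (5.3) to another factor. Writing $[\,\cdot\,;\cdot\,]_\tau$ for the conditional bracket, we get
$$
[\mathbf 1_P;\Sigma]_\tau\le\sqrt{\xi_0}+C\omega y. \tag{5.4}
$$
Given $\tau$, both $B$ and $D\setminus B$ are disjoint unions of at most $3^M$ such events, by (5.2). Minkowski's inequality gives
$$
u\le C(\sqrt{\xi_0}+\omega y). \tag{5.5}
$$

Suppose now that $P$ is one of the events making up $B$. Then every $A_i$ is $B$ or $D\setminus B$. With $a_i=h_i(\infty)$, write
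$$
\Sigma=\Big(Y+\sum_ia_i\Big)+\sum_i\big(h_i(\Sigma_i)-a_i\big).
$$
By independence and the second inequality of Lemma 5.1,
$$
[\mathbf 1_P\Sigma;\Sigma]_\tau\le C[\mathbf 1_P;\Sigma]_\tau+\sum_i\big[\mathbf 1_{A_i}(h_i(\Sigma)-a_i);h_i(\Sigma)\big]\le C[\mathbf 1_P;\Sigma]_\tau+Cu.
$$
Sum over $P$, average over $\tau$, and use (5.4) and (5.5). This gives $y\le C(\sqrt{\xi_0}+\omega y)$. Choosing $\omega=1/(2C)$, we conclude that
$$
\limsup_{j\to\infty}\big([\mathbf 1_B;\Sigma]+[\mathbf 1_B\Sigma;\Sigma]\big)<\infty. \tag{5.6}
$$

*Step 4: conclusion.* Return to the tree of Theorem 2.1. If it is infinite, let $o^*$ be its first fork. Define $T_1,\dots,T_M$ below $o^*$ as in Step 1, and let $\tau^0$ consist of the stem of $o$ and the block at $o^*$. Given $\tau^0$, the $T_i$ are i.i.d. with law $\mathbb P^*$.

Choose a set $\mathcal K^0$ of values of $\tau^0$, finite under (H1), and given by a bound on $M$ and $|V_o|$ under (H2). Put
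$$
\mathcal G=\{T\text{ is infinite},\ \tau^0\in\mathcal K^0,\ T_i\in B\text{ for all }i\}.
$$
By taking first $\mathcal K^0$ large and then $\varepsilon$ small, we can make $\mathbb P(T\text{ is infinite},\,\mathcal G^c)$ arbitrarily small.

Let $h$ be the map associated with the stem of $o$. It has no pole in $\mathbb H$, so $\operatorname{Im}(\delta/\gamma)\ge0$, and
$$
\Gamma_o=h(\Sigma_{o^*})=a+\frac i{\gamma^2}\int_0^\infty e^{i\xi\delta/\gamma}e^{i\xi\Sigma_{o^*}}\,d\xi.
$$
Use (5.1) at $o^*$, and apply the Cauchy–Schwarz inequality to two of the independent factors. For $\tau^0\in\mathcal K^0$,
$$
\big|\mathbb E[\mathbf 1_{\mathcal G}\Gamma_o\mid\tau^0]\big|\le|a|+|\gamma|^{-2}\,[\mathbf 1_B;h_1(\Sigma)]\,[\mathbf 1_B;h_2(\Sigma)].
$$
By Step 1, Lemma 5.1 and (5.6), this is bounded uniformly in $j$ and in $\tau^0\in\mathcal K^0$.

Thus every sequence $z_j\to\lambda$ has a subsequence along which $\mathbb E[\mathbf 1_{\mathcal G}\Gamma_o(z_j)]$ is bounded. This function of $z$ is therefore bounded near $\lambda$. By Lemma 1.1, the measure $\mathbb E[\mathbf 1_{\mathcal G}\mu_T]$ has a bounded density near $\lambda$.

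Since $\mathcal G$ does not depend on $\lambda$, this holds near every point of $\mathbb R\setminus\mathcal A$. For a Lebesgue-null Borel set $N\subset\mathbb R\setminus\mathcal A$, we obtain
$$
\bar\mu(N)\le\mathbb P(T\text{ is infinite},\,\mathcal G^c),
$$
and hence $\bar\mu(N)=0$.

Finally, suppose that (H2) holds and that $V$ and the degrees are bounded. We may then let $\mathcal K$ and $\mathcal K^0$ contain all possible values, so that $\mathbb P(\mathcal G)=1$. This proves the last assertion. ∎

## 6. Erdős–Rényi graphs

The limiting eigenvalue distribution $\mu_c$ of $G(n,c/n)$ is the density of states of the standard tree with Poisson offspring law of mean $c$ and $V=0$; see [6]. Here $\mathcal A$ is the set of eigenvalues of finite trees. By [17], it is the set of totally real algebraic integers.

**Theorem 6.1.** *For every $c>0$,*
$$
\mu_c=\sum_{\lambda\in\mathcal A}\mu_c(\{\lambda\})\,\delta_\lambda+f_c(x)\,dx
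$$
*for some $f_c\in L^1(\mathbb R)$. If $c\le1$, then $f_c=0$. If $c>1$, then $f_c>0$ almost everywhere on $\mathbb R$.*

*Proof.* For $c\le1$ the tree is a.s. finite, and the statement is immediate. For $c>1$ the decomposition follows from Theorem 2.1.

By Fatou's theorem, $\pi f_c(\lambda)=\lim_{\eta\downarrow0}\mathbb E\operatorname{Im}\Gamma_o(\lambda+i\eta)$ for almost every $\lambda$. It is thus enough to fix $\lambda\notin\mathcal A$, take $z_j=\lambda+i/j$, and bound $\mathbb E\operatorname{Im}\Gamma_o(z_j)$ away from zero along a subsequence.

*Step 1.* Take $B$ and the subsequence from Section 5, and set $\varphi_j(\xi)=\mathbb E^*[\mathbf 1_Be^{i\xi\Gamma_o}]$ for $\xi\ge0$. This is the Fourier transform of the positive measure $\varrho_j=\mathbb E^*[\mathbf 1_B\,\mathrm{Cau}(\Gamma_o)]$, whose mass is $\mathbb P^*(B)>0$. By Proposition 3.1 we may assume that $\varrho_j$ converges weakly to a measure $\varrho$ of the same mass. Let $\varphi$ be its Fourier transform.

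By (5.6) and Lemma 5.1, $(\varphi_j)$ is bounded in $L^2(0,\infty)$. By Proposition 4.1,
$$
\lim_{L\to\infty}\limsup_{j\to\infty}\int_L^\infty|\varphi_j|^3\,d\xi=0.
$$
Hence $\varphi_j^3\to\varphi^3$ in $L^1(0,\infty)$. The measure $\varrho*\varrho*\varrho$ therefore has a continuous density $f$, which is not identically zero.

*Step 2.* Let $\mathcal S$ be the set of finite sums of Green functions of finite rooted trees, evaluated at $\lambda$. It is stable under addition. It contains $-1/\lambda$, from a single vertex, and $\lambda/(k-\lambda^2)$, from a star with $k$ leaves. The latter numbers tend to zero and eventually have the sign opposite to that of $-1/\lambda$. Thus $\mathcal S$ is dense in $\mathbb R$.

We can therefore choose a list of finite trees whose Green functions have a sum $s(z)$ with $f(-\lambda-s(\lambda))>0$.

*Step 3.* Let $\mathcal G'$ be the event that the subtrees at the children of the root are three fork-rooted trees belonging to $B$, followed by the chosen finite trees. Use (2.1) and $-1/\Sigma=i\int_0^\infty e^{i\xi\Sigma}d\xi$. For a constant $C>0$ independent of $j$,
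$$
\mathbb E[\mathbf 1_{\mathcal G'}\operatorname{Im}\Gamma_o(z_j)]
=C\operatorname{Re}\int_0^\infty e^{i\xi(z_j+s(z_j))}\varphi_j(\xi)^3\,d\xi
\longrightarrow C\pi f(-\lambda-s(\lambda))>0.
$$
Since $\operatorname{Im}\Gamma_o\ge0$ outside $\mathcal G'$, this is the required lower bound. ∎

## 7. The Anderson model on the Bethe lattice

We finally take for $T$ the regular tree of degree $d\ge3$.

**Theorem 7.1.** *For every law of $V$, the density of states is absolutely continuous. If $V$ is bounded, its density is locally bounded outside a closed countable set. If $V$ is bounded and has no atom, its density is bounded.*

*Proof.* If $V$ is constant, $\bar\mu$ is a translate of the Kesten–McKay law, which has a bounded density. Otherwise Theorem 2.1 applies under (H2).

*Step 1.* We show that $\bar\mu$ has no atom, following the computation of Salez [18] with a potential added. Fix any $\lambda\in\mathbb R$. We use the notation of Step 1 in Section 3, with $z=\lambda+i\eta$ and $\eta\downarrow0$.

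The limits $\pi_v=\lim(-i\eta G_v)$ and $\pi_{vw}=\lim(-i\eta\Gamma_{vw})$ are the masses at $\lambda$ of the corresponding spectral measures. Let $S=\{v:\pi_v>0\}$, and let $\partial S$ be the set of vertices outside $S$ with a neighbour in $S$. For $v\in S$, (3.2) gives
$$
\sum_{w\sim v}\theta_{vw}=1-\frac{\eta}{\operatorname{Im}(-1/G_v)}\longrightarrow1-\pi_v.
$$
For adjacent vertices of $S$, (3.5) holds.

Let $v\in\partial S$. Every eigenfunction with eigenvalue $\lambda$ vanishes at $v$. Its values at the neighbours of $v$ therefore sum to zero, and its restrictions to the branches at $v$ solve the eigenvalue equations of those branches. Hence $v$ has at least two neighbours in $S$, and $\pi_{vw}>0$ for each such neighbour $w$.

Conversely, suppose that $\pi_{vw}>0$. An eigenfunction of this branch can be combined with one of another branch so that their values next to $v$ cancel. This gives an eigenfunction of $H$, and so $w\in S$. By (3.6), we obtain
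$$
\sum_{w\sim v,\,w\in S}\theta_{wv}\longrightarrow\sum_{w\sim v,\,w\in S}\frac{\pi_{vw}}{\sum_{u\sim v}\pi_{vu}}=1.
$$

Apply mass transport for fixed $\eta$ and then dominated convergence. This gives
$$
\mathbb P(o\in S)-\mathbb E\pi_o=\tfrac12\,\mathbb E[\mathbf 1_{o\in S}\deg_S(o)]+\mathbb P(o\in\partial S).
$$
Counting the edges between $S$ and $\partial S$, again by mass transport, gives
$$
d\,\mathbb P(o\in\partial S)\ge\mathbb E[\mathbf 1_{o\in S}(d-\deg_S(o))].
$$
Since $1/2\ge1/d$, these two relations imply $\bar\mu(\{\lambda\})=\mathbb E\pi_o=0$.

*Step 2.* As $\mathcal A$ is countable, Step 1 gives $\bar\mu(\mathcal A)=0$. Thus $\bar\mu$ is absolutely continuous by Theorem 2.1.

Suppose that $V$ is bounded. The points having no neighbourhood on which the density is bounded form a closed set, and this set is contained in $\mathcal A$ by Theorem 2.1.

If in addition $V$ has no atom, then $\mathcal A$ is empty. Indeed, on a finite tree, $\det(H-\lambda)$ is a non-zero polynomial in independent non-atomic variables, so it vanishes with probability zero. The density is then locally bounded everywhere and has compact support, hence it is bounded. ∎
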